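\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{note}{Note}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[The exact $g$-function of the Lieb--Liniger gas]
{Poisson summation and the exact $g$-function of the Lieb--Liniger gas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The partition function of the repulsive Lieb--Liniger gas grows exponentially with the volume, at a rate given by the Yang--Yang equation. We prove the conjectured formula for its prefactor, which equals $1$ on the circle and involves a ratio of Fredholm determinants on an interval. The error is exponentially small in the volume, at all temperatures and densities and also for generalized Gibbs weights.
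\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The one-dimensional Bose gas with repulsive contact interaction was diagonalized by Lieb and Liniger on the circle \cite{LL} and by Gaudin on an interval \cite{Gau}. Yang and Yang derived from the Bethe equations an integral equation for its pressure \cite{YY}. Their prediction became a theorem in the work of Dorlas, Lewis and Pul\'e \cite{DLP}, who showed by large deviation methods that the grand partition function on a circle of length $L$ satisfies $\Xi_L=e^{LP+o(L)}$, with $P$ determined by the Yang--Yang equation.

The term of order $1$ in $\log\Xi_L$ is more delicate. In the presence of walls it defines the \emph{$g$-function}, which extends the noninteger ground-state degeneracy of Affleck and Ludwig \cite{AL} away from criticality. A first formula for Bethe-Ansatz systems with diagonal scattering \cite{LMSS} turned out to be incomplete. Woynarovich \cite{W1} found that the fluctuations around the Yang--Yang saddle point contribute a Fredholm determinant, but his calculation produced such a factor on the circle as well, where none was expected. The formula that is now accepted was conjectured by Dorey, Fioravanti, Rim and Tateo \cite{DFRT} in the setting of relativistic field theory. It was subsequently derived for general diagonal scattering by Pozsgay \cite{Poz} and Woynarovich \cite{W2}, through a functional integral with a corrected measure, and by Kostov, Serban and Vu \cite{KSV2}, through a graph expansion. These derivations are formal. The functional integral is evaluated without error estimates, and the graph expansion is a series in the fugacity in which the limit $L\to\infty$ is taken term by term. For the Bose gas at arbitrary density we know of no rigorous evaluation beyond the leading order of \cite{DLP}.

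Here we prove the $g$-function formula for the Lieb--Liniger gas, whose Bethe equations are exact in finite volume. At every temperature and chemical potential we show that
\begin{equation*}
\Xi_L=g\,e^{LP}\bigl(1+O(e^{-L/\xi})\bigr)
\end{equation*}
for some $\xi>0$. On the circle $g=1$, and on an interval with Dirichlet or repulsive Robin walls $g$ is the conjectured expression. In particular there are no corrections in powers of $1/L$. The estimate persists for complex chemical potentials near the real axis, and the kinetic energy may be replaced by an even polynomial in the momentum.

Section \ref{sec2} states the result as Theorem \ref{main:thm}, followed by corollaries on the canonical ensemble and on the low-temperature limit. Section \ref{sec3} contains the proofs. Our starting point is the idea behind van Diejen's recent proof of a Gaudin-type norm formula for the Hall--Littlewood polynomials \cite{vD}: a sum over Bethe roots is Poisson-resummed and pulled back along the Bethe map, after which each term is controlled by moving the spectral variables in a complex direction dictated by its dual index. For the partition function this shows that all terms with nonzero dual index are exponentially small, with enough uniformity in the particle number to settle the case of small fugacity. The Gaudin determinant, which cancels in \cite{vD}, now survives and generates the Fredholm determinants. To reach arbitrary fugacity we prove that $|\Xi_Le^{-LP}|\le e^{o(L)}$ in a complex neighborhood of the real axis. The two-constants theorem then spreads the exponential estimate along the whole axis.

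\begin{remark}
Poisson summation over quantum numbers goes back to Berry and Tabor \cite{BT}, and was applied formally to the Lieb--Liniger spectrum in \cite{UKR}. Cluster expansions based on the Bethe equations are due to Kato and Wadati \cite{KW} and to Kostov, Serban and Vu \cite{KSV1,KSV2}. The expansion over roots with multiplicities in Section \ref{poisson:sec} and the summation of trees and loops in Lemma \ref{zero:lem} follow \cite{KSV2}; the latter is a form of multivariate Lagrange inversion, cf.\ \cite{Ges}. What is new in that part of the proof is the error estimate.
\end{remark}

\begin{remark}
For the complex bound we regard the Gibbs weights as a mean-field perturbation of independent random variables, in the spirit of \cite{Bol}. We also represent complex weights by probability measures in the complex plane, a device borrowed from work on the sign problem \cite{Sal,Wei}. The theorem of \cite{DLP} is not used. Neither is a quantum transfer matrix, which is the usual tool for surface free energies of spin chains \cite{KP}.
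\end{remark}

\begin{note}
We write $\mathbb{N}=\{1,2,\ldots\}$ and $x_+=\max(x,0)$. The letter $C$ denotes positive constants that may change from line to line. They depend neither on $L$ nor on the state of the gas, and are locally uniform in the parameter $h$ introduced below. In all estimates $L$ is assumed to be sufficiently large.
\end{note}

\section{Main result}\label{sec2}

\subsection{Bethe roots and partition functions}
Fix $c>0$ and $a,b\in(0,\infty]$. Let
\begin{equation*}
H_N=-\sum_{1\le j\le N}\partial_{x_j}^2+2c\sum_{1\le j<l\le N}\delta(x_j-x_l)
\end{equation*}
act on symmetric functions of $N$ points that lie either on the \emph{circle} $\R/L\Z$ or in the \emph{interval} $[0,L]$. In the second case we impose $\partial_{x_j}\psi=a\psi$ at $x_j=0$ and $\partial_{x_j}\psi=-b\psi$ at $x_j=L$, where the value $\infty$ stands for the Dirichlet condition. For $u\in(0,\infty]$ put
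\begin{equation*}
\theta_u(k):=2\arctan(k/u),\qquad K_u:=\theta_u',\qquad \theta:=\theta_c,\qquad K:=K_c .
\end{equation*}
The \emph{Bethe map} $\Phi:\R^N\to\R^N$ is given on the circle and on the interval, respectively, by
\begin{subequations}
\begin{align}
\Phi_j(k)&:=Lk_j+\sum_{l\ne j}\theta(k_j-k_l),\\
\Phi_j(k)&:=2Lk_j+\theta_a(k_j)+\theta_b(k_j)+\sum_{l\ne j}\bigl(\theta(k_j-k_l)+\theta(k_j+k_l)\bigr).
\end{align}
\end{subequations}
It is the gradient of a function whose Hessian is at least $L\cdot\mathrm{Id}$, and hence it is a diffeomorphism \cite{YY}. Let $\Lambda_N$ be the set of strictly decreasing sequences $I=(I_1,\ldots,I_N)$ with entries in $\Z+\frac{N-1}{2}$ (circle) or in $\mathbb{N}$ (interval). The \emph{Bethe roots} are the components of $k(I):=\Phi^{-1}(2\pi I)$.

\begin{proposition}[{\cite{Dor}, \cite[Theorem 2.1]{vDE}}]\label{spectrum:prp}
The spectrum of $H_N$ is discrete and consists, with multiplicities, of the numbers $\sum_jk_j(I)^2$, $I\in\Lambda_N$.
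\end{proposition}

The parameters $a,b$ are finite in \cite{vDE}, and the Dirichlet case is obtained as a limit. Indeed, the quadratic forms increase to the Dirichlet form, so each eigenvalue converges, while each $k_j(I)$ converges and stays within $\pi N/L$ of $\pi I_j/L$.

Let $w$ be a real even polynomial of degree $2d\ge2$ with positive leading coefficient. We define
\begin{equation}\label{Xi}
Z_{N,L}:=\sum_{I\in\Lambda_N}e^{-\sum_jw(k_j(I))},\qquad \Xi_L(h):=\sum_{N\ge0}e^{hN}Z_{N,L},
\end{equation}
with $Z_{0,L}=1$. The series converges for all $h\in\mathbb{C}$ (Lemma \ref{tame:lem}). For $w(k)=\beta k^2$ and $h=\beta\mu$ it equals $\sum_N\operatorname{Tr}e^{-\beta(H_N-\mu N)}$. Other choices of $w$ describe generalized Gibbs ensembles.

\subsection{Yang--Yang equation and Fredholm determinants}
Let
\begin{equation*}
(\K f)(k):=\frac1{2\pi}\int_\R K(k-q)f(q)\,\dd q,
\end{equation*}
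so that $\K1=1$. The Yang--Yang equation reads
\begin{equation}\label{YY}
\varepsilon_h=w-h-\K\ell_h,\qquad\text{where}\quad \ell_h:=\log(1+e^{-\varepsilon_h}).
\end{equation}
Put $n_h:=1/(1+e^{\varepsilon_h})$ and $K^\pm(k,q):=K(k-q)\pm K(k+q)$. We denote by $D^\pm(h)$ the Fredholm determinant $\det(1-\K^\pm)$ of the operator $\K^\pm$ on $(0,\infty)$ with kernel $\frac1{2\pi}K^\pm(k,q)n_h(q)$, and we set
\begin{subequations}
\begin{align}
P(h)&:=\frac1{2\pi}\int_\R\ell_h(k)\,\dd k,\\
\log g_a(h)&:=\frac1{4\pi}\int_\R\bigl(K_a(k)-K(2k)\bigr)\ell_h(k)\,\dd k-\frac{\ell_h(0)}4+\frac12\log\frac{D^-(h)}{D^+(h)} .\label{g}
\end{align}
\end{subequations}
The following facts are essentially classical. A proof is included in Section \ref{prelim:sec}.

\begin{proposition}[Yang--Yang Equation]\label{YY:prp}
For $h\in\R$, Eq.~\eqref{YY} has a unique real solution with $\varepsilon_h-w$ bounded and continuous. This solution is even. The functions $P$ and $\log g_a$ are real analytic, $P''>0$, and $P'(\R)=(0,\infty)$.
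\end{proposition}

\subsection{The $g$-function formula}
Let $g:=1$ on the circle and $g:=g_ag_b$ on the interval.

\begin{theorem}[Exact $g$-Function]\label{main:thm}
For every compact interval $J\subset\R$ there are a complex neighborhood $U$ of $J$ and constants $C,\xi>0$ such that, for all sufficiently large $L$,
\begin{equation}\label{main}
\forall h\in U:\qquad\Bigl|\frac{\Xi_L(h)}{g(h)\,e^{LP(h)}}-1\Bigr|\le Ce^{-L/\xi}.
\end{equation}
\end{theorem}

The expression \eqref{g} is that of \cite{DFRT}, in the form given in \cite[Eq.~(2.23)]{Poz} and \cite[Eq.~(2.13)]{KSV2}. The theorem has a counterpart at fixed particle number.

\begin{corollary}[Canonical Ensemble]\label{can:cor}
Let $N/L$ range over a compact subset of $(0,\infty)$ and define $h$ by $P'(h)=N/L$. Then
\begin{equation*}
Z_{N,L}=\frac{g(h)\,e^{LP(h)-Nh}}{\sqrt{2\pi LP''(h)}}\bigl(1+O(L^{-1})\bigr).
\end{equation*}
\end{corollary}

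For $\mu>0$, let $f$ be the zero-temperature dressed energy, i.e., the solution of $f=k^2-\mu-\K(-f)_+$ with $f-k^2$ bounded. It is negative precisely on an interval $(-Q,Q)$, see Section \ref{cor:sec}. The dressed charge $\mathcal{Z}$ is defined by $\mathcal{Z}=1+\K(1_{[-Q,Q]}\mathcal{Z})$, and $\mathsf{K}:=\mathcal{Z}(Q)^2$ is the Luttinger parameter.

\begin{corollary}[Ground-State Degeneracy]\label{AL:cor}
For $w(k)=\beta k^2$ and $h=\beta\mu$ with $\mu>0$, one has $\lim_{\beta\to\infty}e^{\beta E_a}g_a=\mathsf{K}^{1/4}$, where
\begin{equation*}
E_a:=\frac1{4\pi}\int_{-Q}^Q\bigl(K_a(k)-K(2k)\bigr)f(k)\,\dd k-\frac{f(0)}4 .
\end{equation*}
\end{corollary}

\begin{remark}
By \eqref{main}, the Lee--Yang zeros of $\Xi_L$ do not accumulate at any real $h$. By Cauchy's estimates, the $j$th cumulant of the particle number equals $LP^{(j)}(h)+(\log g)^{(j)}(h)+O(e^{-L/\xi})$. Our proof does not identify the optimal value of $\xi$.
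\end{remark}

\section{Proof of the $g$-function formula}\label{sec3}
Adding a constant to $w$ amounts to shifting $h$, so in proving the theorem we may assume that $w(k)\ge2\gamma(1+k^{2d})$ on $\R$ for some $\gamma>0$. We put
\begin{equation*}
\boxed{z:=e^h,\qquad \eta:=\tfrac14\min(1,a,b,c),\qquad \Upsilon(x):=e^{-\gamma x^{2d}}.}
\end{equation*}
For real $x$ and bounded complex $s$, any polynomial in $x$ times $e^{-w(x+s)}$ is $O(\Upsilon(x))$. Since $K$ is even and decreasing in $|k|$, we also have
\begin{equation}\label{window}
\K1_{[-R,R]}\le\theta(R)/\pi\qquad\text{and}\qquad\lim_{R\to\infty}R^2\bigl(1-\theta(R)/\pi\bigr)=\infty .
\end{equation}

\subsection{Preliminaries}\label{prelim:sec}

\begin{proof}[Proof of Proposition \ref{YY:prp}]
In terms of $\varphi:=w-h-\varepsilon_h$, Eq.~\eqref{YY} becomes
\begin{equation}\label{phi}
\varphi=\K\log(1+ze^{\varphi-w}).
\end{equation}
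Let $M$ be large and $2\gamma R^2=h+M$. For $0\le\varphi\le M$ the right-hand side lies between $0$ and $\log2+(h+M)\theta(R)/\pi$, which is at most $M$ by \eqref{window}. It therefore maps the set $\{0\le\varphi\le M\}\subset C_b(\R)$ into itself, and it contracts the supremum norm there by the factor $1/(1+e^{-h-M})$. This gives existence and uniqueness, and evenness follows from uniqueness.

Since $\|n_h\|_\infty<1$, the implicit function theorem shows that the solution $\varphi_h\in C_b(\R)$ is holomorphic in $h$ near $\R$. In the same way it is holomorphic in $z$ near $z=0$, where it vanishes. These properties pass to $P$ and $\log g_a$, because
\begin{equation}\label{traces}
\log D^\pm=-\sum_{l\ge1}\frac1l\int_{(0,\infty)^l}\prod_{j\in\Z/l\Z}K^\pm(k_j,k_{j+1})\,n_h(k_j)\,\frac{\dd k_j}{2\pi}
\end{equation}
and the $l$th integral is bounded by $C\|n_h\|_1\|n_h\|_\infty^{l-1}$.

The function $\rho_h:=-\partial_h\varepsilon_h$ solves
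\begin{equation}\label{rho}
\rho_h=1+\K(n_h\rho_h),
\end{equation}
so for real $h$ it is even, bounded and at least $1$. We have $2\pi P'=\int n_h\rho_h$. The function $y:=\partial_h(n_h\rho_h)$ satisfies $y=n_h(1-n_h)\rho_h^2+n_h\K y$. Integrating this against $\rho_h$ and using \eqref{rho} gives $2\pi P''=\int y=\int n_h(1-n_h)\rho_h^3>0$. Finally, $P'\to0$ as $z\to0$, while $2\pi P\ge\int(h-w)_+$ grows superlinearly as $h\to\infty$.
\end{proof}

\subsection{Poisson summation over the Bethe roots}\label{poisson:sec}
Let $\mathcal{W}$ be the group of permutations (circle) or of signed permutations (interval) of $N$ coordinates. The Bethe map commutes with $\mathcal{W}$, so it restricts to a diffeomorphism of the fixed subspace of any element of $\mathcal{W}$, with positive Jacobian.

Take $m,s\ge0$ and $r\in\mathbb{N}^m$ with $r_1+\cdots+r_m+s=N$, where $s=0$ on the circle. Consider the subspace of vectors that consist of $r_1$ entries $k_1$, \dots, $r_m$ entries $k_m$, and $s$ zeros. In the coordinates $k_1,\ldots,k_m$ the restricted map $\Phi^{r,s}$ reads, in the two respective cases,
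\begin{align*}
\Phi^{r,s}_j(k)&=Lk_j+\sum_{l\ne j}r_l\theta(k_j-k_l),\\
\Phi^{r,s}_j(k)&=2Lk_j+\theta_a(k_j)+\theta_b(k_j)+2s\theta(k_j)+(r_j-1)\theta(2k_j)\\
&\qquad+\sum_{l\ne j}r_l\bigl(\theta(k_j-k_l)+\theta(k_j+k_l)\bigr).
\end{align*}
For $\alpha\in\Z^m$ we define
\begin{equation}\label{Jalpha}
\mathcal{I}^{r,s}_\alpha:=\int_{\R^m}e^{\ii\langle\alpha,\Phi^{r,s}(k)\rangle}\,e^{-\sum_jr_jw(k_j)}\det D\Phi^{r,s}(k)\,\frac{\dd k}{(2\pi)^m},
\end{equation}
which is read as $1$ if $m=0$.

\begin{proposition}[Poisson Expansion]\label{poisson:prp}
One has
\begin{equation}\label{poisson}
Z_{N,L}=\sum_{m,r,s}c_{r,s}\sum_{\alpha\in\Z^m}\pm\,\mathcal{I}^{r,s}_\alpha ,
\end{equation}
where the sign is $+$ for $\alpha=0$, and where, in the two respective cases,
\begin{equation*}
c_{r,s}=\frac1{m!}\prod_{j=1}^m\frac{(-1)^{r_j-1}}{r_j},\qquad c_{r,s}=\binom{-1/2}{s}\frac1{m!}\prod_{j=1}^m\frac{(-1)^{r_j-1}}{2r_j}.
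\end{equation*}
\end{proposition}

\begin{proof}
Let $I$ run through $(\Z+\frac{N-1}2)^N$ (circle) or $\Z^N$ (interval). The stabilizer of $I$ in $\mathcal{W}$ is generated by reflections. Hence $\sum_{\tau I=I}\det\tau$ equals $1$ if the stabilizer is trivial and $0$ otherwise. The set $\Lambda_N$ represents the free orbits, so
\begin{equation*}
Z_{N,L}=\frac1{|\mathcal{W}|}\sum_{\tau\in\mathcal{W}}\det\tau\sum_{I:\,\tau I=I}e^{-\sum_jw(k_j(I))}.
\end{equation*}
The inner sum depends only on the conjugacy class of $\tau$. On the circle, counting permutations by cycle type gives the coefficients $c_{r,s}$.

On the interval, a cycle of length $l$ is positive or negative according to the product of its signs. Each kind makes up a fraction $1/(2l)$ of the signed permutations of $l$ letters. A positive cycle is conjugate to an ordinary one. A negative cycle has determinant $(-1)^l$ and fixes only the zero vector. Negative cycles of total length $s$ thus contribute the coefficient of $t^s$ in $\exp\sum_l(-t)^l/(2l)=(1+t)^{-1/2}$, which again gives $c_{r,s}$.

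The inner sum now extends over a translate of $\Z^m$ by a vector in $\frac12\Z^m$. Its summand is a Schwartz function of $I\in\R^m$, because $(\Phi^{r,s})^{-1}$ differs from an invertible linear map by a bounded function with bounded derivatives of all orders. Poisson summation followed by the substitution $2\pi I=\Phi^{r,s}(k)$ yields \eqref{poisson}.
\end{proof}

The next lemma takes the place of the degree estimates in \cite[Section 3.3]{vD}.

\begin{lemma}[Nonzero Modes]\label{nonzero:lem}
The terms of \eqref{poisson} with $\alpha\ne0$ add up to at most $C^Ne^{-\eta L/2}$ in absolute value.
\end{lemma}

\begin{proof}
In \eqref{Jalpha} we move $k_j$ to $\R+\ii y_j$, where $y_j:=\eta\operatorname{sgn}\alpha_j$. No singularities are crossed. The function $K_u(k)=(u-\ii k)^{-1}+(u+\ii k)^{-1}$ has positive real part for $|\operatorname{Im}k|<u<\infty$, so in that strip $\operatorname{Im}\theta_u(k)$ has the sign of $\operatorname{Im}k$.

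Apart from its linear part, $\langle\alpha,\Phi^{r,s}(k)\rangle$ is a combination with nonnegative coefficients of the functions
\begin{equation*}
\alpha_j\theta_u(k_j)\quad(u=a,b,c),\qquad\alpha_j\theta(2k_j),\qquad\Bigl(\frac{\alpha_j}{r_j}\pm\frac{\alpha_l}{r_l}\Bigr)\theta(k_j\pm k_l).
\end{equation*}
Since $\operatorname{sgn}$ is odd and nondecreasing, $y_j\pm y_l$ either vanishes or has the sign of $\alpha_j/r_j\pm\alpha_l/r_l$. All these functions therefore have nonnegative imaginary part on the new contour, and $\operatorname{Im}\langle\alpha,\Phi^{r,s}\rangle\ge\eta L\sum_j|\alpha_j|$ there.

The absolute row sums of $D\Phi^{r,s}$ are at most $C(L+N)$, and $|e^{-r_jw(k_j)}|\le C^{r_j}\Upsilon(\operatorname{Re}k_j)$. Hence
\begin{equation*}
\sum_{\alpha\ne0}|\mathcal{I}^{r,s}_\alpha|\le C^N(L+N)^m\sum_{\alpha\neq0}e^{-\eta L\sum_j|\alpha_j|}\le C^N(L+N)^me^{-\eta L}.
\end{equation*}
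For each $m\le N$ there are at most $2^N$ pairs $(r,s)$, and $|c_{r,s}|\le1/m!$. It remains to observe that $\sum_{m\le N}(L+N)^m/m!\le(2/\eta)^Ne^{\eta(L+N)/2}$.
\end{proof}

\begin{lemma}[Zero Mode, cf.\ \cite{KSV2}]\label{zero:lem}
The terms of \eqref{poisson} with $\alpha=0$ add up to the coefficient of $z^N$ in $g\,e^{LP}$.
\end{lemma}

\begin{proof}
We compute with formal power series in $z$ and begin with the interval. Here
\begin{equation}\label{gaudin}
\partial_l\Phi^{r,s}_j=\delta_{jl}\Bigl(V(k_j)+\sum_{p=1}^mr_pK^+(k_j,k_p)\Bigr)-r_lK^-(k_j,k_l),
\end{equation}
with $V(k):=2L+K_a(k)+K_b(k)-2K(2k)+2sK(k)$. Expand the determinant in principal minors of the last term, and multiply out the remaining diagonal factors. This gives a sum over directed graphs on $\{1,\ldots,m\}$ in which each vertex $j$ is of one of three kinds:
\begin{itemize}
\item a root, with weight $V(k_j)$;
\item the tail of one positive arrow $j\to p$, with weight $r_pK^+(k_j,k_p)$;
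\item the tail of one negative arrow $j\to l$, with weight $r_lK^-(k_j,k_l)$.
\end{itemize}
Loops are allowed. The negative arrows form disjoint cycles, each of which carries an additional factor $-1$. A connected component thus consists of a root, a positive cycle or a negative cycle, with trees of positive arrows pointing towards it.

Fix $s$. Every vertex is summed over $r_j$ and integrated over $k_j$ against
\begin{equation*}
\frac{(-1)^{r_j-1}}{r_j}\,z^{r_j}e^{-r_jw(k_j)}\,\frac{\dd k_j}{4\pi}.
\end{equation*}
By the exponential formula, the trees attached to the vertex $j$ multiply its weight by $e^{r_j\varphi(k_j)}$, where
\begin{equation*}
\varphi(k)=\frac1{4\pi}\int_\R K^+(q,k)\log\bigl(1+ze^{\varphi(q)-w(q)}\bigr)\,\dd q .
\end{equation*}
So $\varphi$ is even, and it is the unique formal solution of \eqref{phi}, i.e., the Taylor series of $\varphi_h$. The sum over $r_j$ now produces $\ell_h(k_j)$ at a root. At a vertex of a cycle it produces $n_h(k_j)$, because the incoming arrow of the cycle supplies a factor $r_j$.

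The components with a root therefore contribute $\frac1{4\pi}\int V\ell_h$. The integrand of a cycle is even in each variable, so by \eqref{traces} the positive and negative cycles contribute $-\log D^+$ and $\log D^-$. Using the exponential formula once more, the sum over all graphs is
\begin{equation*}
\frac{D^-}{D^+}\exp\Bigl(LP+\frac1{4\pi}\int_\R\bigl(K_a(k)+K_b(k)-2K(2k)\bigr)\ell_h(k)\,\dd k+s\varphi(0)\Bigr).
\end{equation*}
Since $\sum_s\binom{-1/2}{s}z^se^{s\varphi(0)}=e^{-\ell_h(0)/2}$, summation over $s$ gives $g_ag_be^{LP}$.

On the circle, \eqref{gaudin} holds with $V=L$ and with both $K^\pm(k,q)$ replaced by $K(k-q)$, and the measure is $\dd k/2\pi$. The trees again lead to \eqref{phi}. The two kinds of cycles cancel, which leaves $e^{LP}$.
\end{proof}

The function $ge^{LP}$ is holomorphic in a disc around $z=0$ that does not depend on $L$, and $|P|\le\eta/4$ for small $z$. The two lemmas thus provide $z_0>0$ such that
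\begin{equation}\label{small}
|\Xi_Le^{-LP}-g|\le Ce^{-\eta L/4}\qquad\text{for}\quad|z|\le z_0 .
\end{equation}

\subsection{Occupation numbers}
To pass beyond small fugacity, we treat both geometries at once by means of the following notation.
\begin{equation*}
\begin{array}{c|c|c}
&\text{circle}&\text{interval}\\ \hline
X&\R&[0,\infty)\\
\lambda&\dd x/2\pi&\dd x/\pi\\
X_L&\frac{2\pi}L(\Z+\frac12)&\frac\pi L\mathbb{N}\\
\Theta(k,q)&\theta(k-q)-\pi&\frac12\bigl(\theta(k-q)+\theta(k+q)\bigr)\\
\omega(k)&0&\frac12\bigl(\theta_a(k)+\theta_b(k)-\theta(2k)\bigr)
\end{array}
\end{equation*}
The kernel $\Gamma:=\partial_1\Theta$ is symmetric and $|\partial_2\Theta|\le\Gamma$. For even $f$,
\begin{equation}\label{Gamma}
\int_X\Gamma(k,q)f(q)\,\lambda(\dd q)=(\K f)(k),\qquad\int_Xf\,\dd\lambda=\frac1{2\pi}\int_\R f\,\dd k.
\end{equation}
Moreover, $X$ splits into intervals of $\lambda$-measure $1/L$ that contain one point of $X_L$ each, so
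\begin{equation}\label{riemann}
\Bigl|\sum_{x\in X_L}f(x)-L\int_Xf\,\dd\lambda\Bigr|\le\int_X|f'|\,\dd x .
\end{equation}

A \emph{configuration} is a finite set $\sigma\subset X_L$, which we identify with its indicator function $(\sigma_x)_{x\in X_L}$. Configurations with $N$ points correspond bijectively to $I\in\Lambda_N$, via $\sigma=\{(2\pi I_j-\pi N)/L\}$ on the circle and $\sigma=\{\pi I_j/L\}$ on the interval. We label the Bethe roots accordingly as $k_x$, $x\in\sigma$. The Bethe equations then say that $u_\sigma(k_x)=x$, where
\begin{equation}\label{count}
u_\sigma(k):=k+\frac{\omega(k)}L+\frac1L\sum_{y\in\sigma}\Theta(k,k_y).
\end{equation}
For $L\ge4/c$ we have $u_\sigma'\ge\frac12$, and in the case of the interval $u_\sigma$ is odd. So $u_\sigma$ is a diffeomorphism of $X$. Its inverse $\kappa_\sigma$ satisfies $\kappa_\sigma(x)=k_x$ for $x\in\sigma$. We write
\begin{equation*}
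E(\sigma):=\sum_{x\in\sigma}w(k_x),\qquad W_h(\sigma):=e^{h|\sigma|-E(\sigma)-LP(h)},
\end{equation*}
so that $\Xi_Le^{-LP}=\sum_\sigma W_h(\sigma)$.

\begin{lemma}[A Priori Bound]\label{tame:lem}
For real $h$ one has $\sum_\sigma e^{h|\sigma|-E(\sigma)/2}\le e^{CL}$.
\end{lemma}

\begin{proof}
Let $|\sigma|=N$. By \eqref{count} and \eqref{window}, the image of $[-R,R]\cap X$ under $u_\sigma$ contains at most $1+(LR+N\theta(R))/\pi$ points of $X_L$. Hence
\begin{equation*}
E(\sigma)\ge2\gamma R^2\bigl((1-\theta(R)/\pi)N-1-LR/\pi\bigr).
\end{equation*}
In view of \eqref{window}, for every $A>0$ there is a constant $C_A$ with $E(\sigma)/4\ge AN-C_AL$.

Next, $|x|\le|k_x|+C(N+1)/L$ for $x\in\sigma$. With $s:=L/(L+N)$ this gives $s\sum_{x\in\sigma}|x|\le E(\sigma)/4+CN$, and therefore
\begin{equation*}
\sum_{|\sigma|=N}e^{-E(\sigma)/4}\le\frac{e^{CN}}{N!}\Bigl(\sum_{x\in X_L}e^{-s|x|}\Bigr)^N\le\frac{e^{CN}(L+N)^N}{N!}\le e^{C(L+N)}.
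\end{equation*}
Combine the two estimates, with $A$ large, and sum over $N$.
\end{proof}

We measure distances between configurations in the dual $\mathcal{H}^*$ of the Sobolev space $\mathcal{H}$ of complex functions on $X$ with
\begin{equation*}
\|f\|^2:=\int_X\bigl(|f|^2+|f'|^2\bigr)(1+|x|)^{\frac12-4d}\,\dd x<\infty .
\end{equation*}
The space $\mathcal{H}$ contains all $f$ with $|f|+|f'|=O((1+|x|)^{2d-1})$. By the Sobolev inequality on unit intervals, the Dirac measures satisfy
\begin{equation*}
\max(1,\|\delta_x\|)\le v(x):=C_0(1+|x|)^{2d-\frac14}
\end{equation*}
for a suitable $C_0$. The exponents are chosen so that
\begin{equation}\label{moments}
\sum_{x\in X_L}e^{sv(x)}\Upsilon(x)\le C_sL\qquad\text{for every }s>0.
\end{equation}
For a finitely supported $\zeta:X_L\to\mathbb{C}$ we put $\nu_\zeta:=\frac1L\sum_x\zeta_x\delta_x\in\mathcal{H}^*$.

\begin{lemma}[Independent Occupation Numbers]\label{pinelis:lem}
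Let $\zeta_x$, $x\in X_L$, be independent complex random variables with $|\zeta_x|\le2$ and $\mathbb{P}(\zeta_x\ne0)\le B\Upsilon(x)$. For every $s_0>0$ there is a constant $C$, independent of $B$, such that
\begin{equation*}
\mathbb{P}\bigl(\|\nu_\zeta-\E\nu_\zeta\|\ge t\bigr)\le2e^{-L(st-CBs^2)}\qquad(t\ge0,\ 0\le s\le s_0).
\end{equation*}
\end{lemma}

\begin{proof}
Independent centered random vectors $Y_x$ in a separable Hilbert space satisfy \cite[Theorem 3.1]{Pin}
\begin{equation*}
\mathbb{P}\Bigl(\Bigl\|\sum_xY_x\Bigr\|\ge Lt\Bigr)\le2\exp\Bigl(-sLt+\sum_x\E\bigl(e^{s\|Y_x\|}-1-s\|Y_x\|\bigr)\Bigr).
\end{equation*}
For $Y_x=(\zeta_x-\E\zeta_x)\delta_x$ the expectation on the right is at most $4Bs^2v(x)^2e^{4s_0v(x)}\Upsilon(x)$. Now use \eqref{moments}.
\end{proof}

\subsection{Concentration at real chemical potential}
Let $h$ be real. The thermodynamic counterpart of \eqref{count} is
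\begin{equation}\label{uh}
u_h(k):=k+\int_X\Theta(k,q)n_h(q)\rho_h(q)\,\lambda(\dd q).
\end{equation}
By \eqref{rho} and \eqref{Gamma} we have $u_h'=\rho_h\ge1$. We put
\begin{equation*}
\kappa_h:=u_h^{-1},\qquad p_h:=n_h\circ\kappa_h,\qquad\nu_h:=p_h\lambda\in\mathcal{H}^*.
\end{equation*}
For $\kappa=\kappa_h$, or $\kappa=\kappa_{\sigma'}$ with $\sigma'$ a configuration, let
\begin{equation}\label{bernoulli}
\B_h^\kappa(\sigma):=\exp\Bigl(-\sum_{x\in\sigma}\varepsilon_h(\kappa(x))-\sum_{x\in X_L}\ell_h(\kappa(x))\Bigr).
\end{equation}
This is the probability of $\sigma$ when the sites $x$ are occupied independently with probabilities $n_h(\kappa(x))$.

\begin{proposition}[Gaussian Concentration]\label{conc:prp}
There is a constant $c_0>0$ such that, locally uniformly in $h\in\R$,
\begin{equation}\label{conc}
\sum_{\sigma:\ \|\nu_\sigma-\nu_h\|\ge t}W_h(\sigma)\le\exp\bigl(-c_0t^2L+CL^{4/5}\bigr)\qquad(0\le t\le1).
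\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: comparison with \eqref{bernoulli}.} By \eqref{Gamma}, \eqref{count} and \eqref{riemann},
\begin{equation*}
LP+\sum_{x\in\sigma}(\K\ell_h)(k_x)=\int_X(Lu_\sigma'-\omega')\ell_h\,\dd\lambda=\sum_{x\in X_L}\ell_h(\kappa_\sigma(x))+O(1),
\end{equation*}
uniformly in $\sigma$. Since $w-h=\varepsilon_h+\K\ell_h$, it follows that $W_h(\sigma)\le C\,\B_h^{\kappa_\sigma}(\sigma)$.

\emph{Step 2: freezing $\kappa_\sigma$.} By Lemma \ref{tame:lem} and the positivity of $P$, there is a constant $M$ such that the configurations with $E(\sigma)>ML$ have total weight at most $e^{-L}$. We discard them. The remaining configurations satisfy
\begin{equation*}
\sum_{x\in\sigma}(1+k_x^{2d})\le CL\qquad\text{and}\qquad\|\kappa_\sigma-\mathrm{id}\|_\infty\le C.
\end{equation*}
Call two of them equivalent if they have equally many Bethe roots in each interval $L^{-1/4}[j,j+1)$, $j\in\Z$. There are at most $CL$ roots, all of size at most $CL^{1/2}$, so the number of classes is at most $(CL)^{CL^{3/4}}\le e^{CL^{4/5}}$.

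Fix a class, choose a member $\sigma'$, and put $\kappa:=\kappa_{\sigma'}$. For $\sigma$ in this class we have $\|u_\sigma-u_{\sigma'}\|_\infty\le CL^{-1/4}$, and hence $\|\kappa_\sigma-\kappa\|_\infty\le CL^{-1/4}$. Now $|\varepsilon_h'(k)|\le C(1+k^{2d})$, and $|\ell_h'(x+s)|\le C\Upsilon(x)$ for bounded $s$. Step 1 therefore gives
\begin{equation}\label{frozen}
W_h(\sigma)\le e^{CL^{3/4}}\,\B_h^\kappa(\sigma).
\end{equation}

\emph{Step 3: stability.} Let $\bar\nu$ be the mean of $\nu_\sigma$ under $\B_h^\kappa$. For $\sigma$ in the class put $\Delta:=\|\nu_\sigma-\bar\nu\|+L^{-1/4}$. We claim that
\begin{equation}\label{stable}
\|\nu_\sigma-\nu_h\|\le C\Delta .
\end{equation}
By \eqref{riemann} and Step 2, $\|\nu_\sigma-(n_h\circ\kappa_\sigma)\lambda\|\le C\Delta$. The functions $\Theta(k,\kappa_\sigma(\cdot))$ and $\Gamma(k,\kappa_\sigma(\cdot))$ are bounded in $\mathcal{H}$, uniformly in $k$. So \eqref{count} becomes
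\begin{equation*}
u_\sigma(k)=k+\int_X\Theta(k,q)n_h(q)u_\sigma'(q)\,\lambda(\dd q)+\chi(k),\qquad\|\chi\|_\infty+\|\chi'\|_\infty\le C\Delta.
\end{equation*}
Subtract \eqref{uh} and put $\psi:=u_\sigma-u_h$. Differentiation gives $\|\psi'\|_\infty\le\|n_h\|_\infty\|\psi'\|_\infty+C\Delta$, whence $\|\psi'\|_\infty\le C\Delta$. The undifferentiated equation then gives $\|\psi\|_\infty\le C\Delta$. Thus $\|\kappa_\sigma-\kappa_h\|_\infty\le C\Delta$ and $\|(n_h\circ\kappa_\sigma)\lambda-\nu_h\|\le C\Delta$, which proves \eqref{stable}.

By \eqref{stable}, the members of the class that occur in \eqref{conc} satisfy $\|\nu_\sigma-\bar\nu\|\ge t':=(t/C-L^{-1/4})_+$. Lemma \ref{pinelis:lem}, with $s$ a small multiple of $t'$, bounds their $\B_h^\kappa$-probability by $2\exp(-c_0t^2L+CL^{1/2})$ for some $c_0\in(0,1]$. Insert this into \eqref{frozen} and sum over the classes.
\end{proof}

\subsection{Complex occupation numbers}
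Fix $h_*\in\R$, and let $\mathcal{B}$ be the Banach space of bounded complex $C^1$ functions on $X$ with bounded derivative. For complex $h$ near $h_*$, the functions $\K\ell_h$ and $u_h-\mathrm{id}$ are bounded and holomorphic in $(h,k)$ for $|\operatorname{Im}k|<\eta$. The implicit function theorem, applied to $u_h\circ\kappa_h=\mathrm{id}$, extends $\kappa_h\in\mathrm{id}+\mathcal{B}$ holomorphically in $h$.

The function $e^{-\varepsilon_h\circ\kappa_h}$ is $O(\Upsilon)$, holomorphic in $h$, and positive at $h_*$. Consequently $p_h$ and $\ell_h\circ\kappa_h$ are holomorphic in a disc around $h_*$, where they are $O(\Upsilon)$ together with their first derivatives in $x$ and $h$. This extends $\nu_h$ and $\B_h:=\B_h^{\kappa_h}$ to that disc. Now $\B_h$ is a complex product measure, with factors $(1-p_h(x),p_h(x))$ on $\{0,1\}$.

\begin{lemma}[Holomorphic Interaction]\label{F:lem}
There are $r_0\in(0,1]$ and a bounded holomorphic function $F(h,S,\tau)$ on the domain $|h-h_*|,\|S\|,|\tau|<r_0$ in $\mathbb{C}\times\mathcal{H}^*\times\mathbb{C}$ with the following properties.
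\begin{enumerate}
\item[(i)] Whenever the arguments lie in this domain,
\begin{equation*}
W_h(\sigma)=b_L(h)\,\B_h(\sigma)\exp\bigl(LF(h,\nu_\sigma-\nu_h,1/L)\bigr),
\end{equation*}
where $b_L(h)$ is independent of $\sigma$ and $C^{-1}\le|b_L(h)|\le C$.
\item[(ii)] $F(h,0,0)=0$ and $\partial_SF(h,0,0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the following equation for $\kappa\in\mathrm{id}+\mathcal{B}$:
\begin{equation}\label{betheC}
\kappa(x)-x+\tau\omega(\kappa(x))+\bigl\langle\nu,\Theta(\kappa(x),\kappa(\cdot))\bigr\rangle=0\qquad(x\in X).
\end{equation}
The functions $\Theta$ and $\omega$ are bounded and holomorphic when the imaginary parts of their arguments are less than $3\eta/2$ in absolute value. So for $\|\operatorname{Im}\kappa\|_\infty<\eta$ the left-hand side is a holomorphic $\mathcal{B}$-valued function of $(\kappa,\nu,\tau)$. By \eqref{uh} it vanishes at $(\kappa_h,\nu_h,0)$ for real $h$. Its derivative in $\kappa$ at that point is
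\begin{equation*}
\psi\mapsto(\rho_h\circ\kappa_h)(\psi+\mathcal{A}\psi),\qquad(\mathcal{A}\psi)(x):=\int_X\frac{\partial_2\Theta(\kappa_h(x),\kappa_h(y))}{\rho_h(\kappa_h(x))}\,\psi(y)\,\nu_h(\dd y).
\end{equation*}
From $|\partial_2\Theta|\le\Gamma$ and \eqref{rho} we see that $\mathcal{A}$ has norm at most $1-1/\|\rho_h\|_\infty<1$ on $C_b(X)$. It also maps $C_b(X)$ boundedly into $\mathcal{B}$. Hence $1+\mathcal{A}$ is invertible on $\mathcal{B}$.

The implicit function theorem now provides a locally unique holomorphic solution $\kappa[\nu,\tau]$ of \eqref{betheC} near $(\nu_{h_*},0)$. It is real for real $(\nu,\tau)$, and $\kappa[\nu_h,0]=\kappa_h$. We define
\begin{equation*}
F(h,S,\tau):=\bigl\langle\nu_h+S,\ \varepsilon_h\circ\kappa_h+h-w\circ\kappa[\nu_h+S,\tau]\bigr\rangle+\int_X\ell_h\circ\kappa_h\,\dd\lambda-P(h).
\end{equation*}
In the test function the terms of degree $2d$ in $x$ cancel, so it depends holomorphically on $(h,S,\tau)$ as an element of $\mathcal{H}$. Thus $F$ is holomorphic, and it is bounded if $r_0$ is small.

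(i) The restriction of $\kappa[\nu_\sigma,1/L]$ to $\sigma$ is a real solution of the Bethe equations. It equals $(k_x)_{x\in\sigma}$ because the Bethe map is injective. The identity therefore holds with $\log b_L=\sum_x\ell_h(\kappa_h(x))-L\int\ell_h\circ\kappa_h\,\dd\lambda$, which is bounded by \eqref{riemann}.

(ii) By analyticity it suffices to treat real $h$ and small real $S$. Put $\nu:=\nu_h+S$, $\kappa:=\kappa[\nu,0]$ and $u(k):=k+\langle\nu,\Theta(k,\kappa(\cdot))\rangle$. Then $u'$ is uniformly close to $\rho_h$, and in the case of the interval $u$ is odd. So $u$ is a diffeomorphism of $X$, with inverse $\kappa$ by \eqref{betheC}. From \eqref{Gamma} we get
\begin{equation*}
P+\langle\nu,(\K\ell_h)\circ\kappa\rangle=\int_Xu'\ell_h\,\dd\lambda=\int_X\ell_h\circ\kappa\,\dd\lambda .
\end{equation*}
Together with \eqref{YY}, this gives
\begin{equation*}
F(h,S,0)=\langle S,\varepsilon_h\circ\kappa_h-\varepsilon_h\circ\kappa\rangle
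-\int_X\int_{\kappa_h(x)}^{\kappa(x)}\bigl(p_h(x)\varepsilon_h'(k)+\ell_h'(k)\bigr)\dd k\,\lambda(\dd x).
\end{equation*}
Since $\ell_h'=-n_h\varepsilon_h'$, the inner integrand vanishes at $k=\kappa_h(x)$. As $\|\kappa-\kappa_h\|_{\mathcal{B}}=O(\|S\|)$, both terms are $O(\|S\|^2)$.
\end{proof}

From now on $r:=r_0/10$. Let $h$ and $h_0$ lie within $r_0/2$ of $h_*$, and let $\|S\|,\|T\|\le4r$. Part (ii) and Cauchy's estimates imply that
\begin{multline}\label{cauchy}
L\bigl|F(h,S+T,1/L)-F(h_0,S,1/L)\bigr|\\
\le C+C_1L\bigl(|h-h_0|\,\|S\|^2+\|S\|\,\|T\|+\|T\|^2\bigr).
\end{multline}

Taking absolute values in a sum against $\B_h$ would lose a factor that is exponential in $L$. The following elementary identity avoids this loss by replacing complex weights with complex occupation numbers.

\begin{lemma}[Positive Representation]\label{circle:lem}
Let $\epsilon\in\{1,-1\}$ and $u\in\mathbb{C}$ with $|u|\le\frac12$. There is a random variable $\zeta$ with $|\zeta|=2$ such that
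\begin{equation*}
\E f(\zeta)=f(0)+u\bigl(f(\epsilon)-f(0)\bigr)
\end{equation*}
for all $f$ holomorphic on the closed disc of radius $2$.
\end{lemma}

\begin{proof}
With respect to the uniform distribution on $|\zeta|=2$, take the density
\begin{equation*}
1+2\operatorname{Re}\Bigl(u\sum_{j\ge1}(\epsilon/\zeta)^j\Bigr).
\end{equation*}
It is nonnegative, and the identity is immediate for $f(\zeta)=\zeta^j$, $j\ge0$.
\end{proof}

\begin{proposition}[Complex Upper Bound]\label{complex:prp}
Every $h_*\in\R$ is the center of a disc on which $|\Xi_Le^{-LP}|\le\exp(CL^{4/5})$.
\end{proposition}

\begin{proof}
Write $h=h_0+\ii y$ with $h_0,y$ real, and let $S_\sigma:=\nu_\sigma-\nu_{h_0}$. We shall require $|y|$ to be small a finite number of times, always independently of $L$. To begin with, $\|\nu_h-\nu_{h_0}\|\le C|y|\le r$. Put
\begin{equation*}
G(\zeta):=\exp\bigl(LF(h,\nu_\zeta-\nu_h,1/L)\bigr),
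\end{equation*}
and let $\tilde G(\sigma)$ equal $G(\sigma)$ if $\|S_\sigma\|\le2r$ and $0$ otherwise. Since $|W_h|\le e^{C|y|L}W_{h_0}$, Proposition \ref{conc:prp} shows that for small $y$ the configurations with $\|S_\sigma\|>2r$ contribute at most $\exp(CL^{4/5})$ to $\sum_\sigma W_h(\sigma)$. By Lemma \ref{F:lem} (i) it remains to bound $\sum_\sigma\B_h(\sigma)\tilde G(\sigma)$.

For $\|S_\sigma\|\le3r$ and $\|\nu_\zeta\|\le r$, Lemma \ref{F:lem} (i) and \eqref{cauchy} give
\begin{equation}\label{compare}
\B_{h_0}(\sigma)\,|G(\sigma+\zeta)|\le CW_{h_0}(\sigma)\,e^{C_1L(|y|\,\|S_\sigma\|^2+\|S_\sigma\|\,\|T\|+\|T\|^2)},
\end{equation}
where $T:=\nu_\zeta-(\nu_h-\nu_{h_0})$.

Let $\Delta_x:=p_h(x)-p_{h_0}(x)$, so that $2|\Delta_x|\le C|y|\Upsilon(x)\le1$. Draw $\sigma$ from the probability measure $\B_{h_0}$. Independently, draw a set $A\subset X_L$ that contains the sites $x$ independently with probabilities $2|\Delta_x|$. For a function of configurations, let $\nabla_x$ denote its value with $x$ occupied minus its value with $x$ empty. Averaging over the site $x$ with parameter $p_h(x)$ is the same as applying
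\begin{equation*}
1+\Delta_x\nabla_x=(1-2|\Delta_x|)+2|\Delta_x|\Bigl(1+\frac{\Delta_x}{2|\Delta_x|}\nabla_x\Bigr)
\end{equation*}
and then averaging with parameter $p_{h_0}(x)$. Hence
\begin{equation}\label{mixture}
\sum_\sigma\B_h(\sigma)\tilde G(\sigma)=\E\,Y,\qquad Y:=\Bigl(\prod_{x\in A}\Bigl(1+\frac{\Delta_x}{2|\Delta_x|}\nabla_x\Bigr)\tilde G\Bigr)(\sigma).
\end{equation}
Here $Y$ is a linear combination of values of $\tilde G$ at configurations that agree with $\sigma$ outside $A$, and the absolute values of the coefficients add up to at most $2^{|A|}$. The passage to infinitely many sites is justified by dominated convergence, since $|\tilde G|\le e^{CL}$ and $\E\,2^{|A|}<\infty$.

Put $v(A):=2\sum_{x\in A}v(x)$, so that $2^{|A|}\le e^{v(A)}$. If $\zeta$ is supported in $A$ and $|\zeta_x|\le2$, then $\|\nu_\zeta\|\le v(A)/L$. We split the expectation \eqref{mixture} into three parts, which depend on a constant $\delta\in(0,r]$.

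(a) \emph{$v(A)\le\delta L$ and $\|S_\sigma\|>r$.} Here $Y=0$ unless $\|S_\sigma\|\le3r$. We apply \eqref{compare} with $\|T\|\le\delta+C|y|$, and then \eqref{conc}. This bounds the contribution by
\begin{equation*}
\exp\bigl(C(\delta+|y|)L-c_0r^2L+CL^{4/5}\bigr).
\end{equation*}
We fix $\delta$ so small that this is at most $\exp(CL^{4/5})$ for all small $y$.

(b) \emph{$v(A)>\delta L$.} By \eqref{moments}, $\E\,e^{sv(A)}\le e^{C_s|y|L}$ for every $s>0$. The contribution is thus at most
\begin{equation*}
e^{CL-s\delta L}\,\E\,e^{(s+1)v(A)}\le\exp\bigl((C-s\delta+C_{s+1}|y|)L\bigr).
\end{equation*}
This is at most $1$ if we first take $s$ large and then $y$ small.

(c) \emph{$v(A)\le\delta L$ and $\|S_\sigma\|\le r$.} Now $\tilde G$ may be replaced by $G$ in the definition of $Y$, and $G(\sigma+\zeta)$ is holomorphic on the polydisc $|\zeta_x|\le2$, $x\in A$. For each $x\in A$ draw $\zeta_x$ independently according to Lemma \ref{circle:lem}, with $\epsilon=1-2\sigma_x$ and $u=\epsilon\Delta_x/(2|\Delta_x|)$. Put $\zeta_x:=0$ for $x\notin A$. This defines $\zeta$ for all $(\sigma,A)$, and on the event under consideration
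\begin{equation*}
Y=\E\bigl(G(\sigma+\zeta)\mid\sigma,A\bigr).
\end{equation*}

Conditionally on $\sigma$ alone, the $\zeta_x$ are independent, have mean $\Delta_x$, and are nonzero with probability at most $C|y|\Upsilon(x)$. By \eqref{riemann}, $T$ differs by $O(1/L)$ from $T_0:=\nu_\zeta-\E(\nu_\zeta\mid\sigma)$, and $\|T_0\|\le1$ on our event. For $|y|\le c_0/(4C_1)$ the right-hand side of \eqref{compare} is therefore at most
\begin{equation*}
CW_{h_0}(\sigma)\exp\bigl(\tfrac12c_0L\|S_\sigma\|^2+C_2L\|T_0\|^2\bigr),
\end{equation*}
with $C_2$ independent of $y$. Apply Lemma \ref{pinelis:lem} with $B=C|y|$ and $s=4C_2t$. For small $y$ it gives
\begin{equation*}
\mathbb{P}\bigl(\|T_0\|\ge t\mid\sigma\bigr)\le2e^{-2C_2Lt^2}\qquad(0\le t\le1).
\end{equation*}
Integrating this tail bound, and likewise \eqref{conc}, we obtain
\begin{equation*}
\E\bigl(e^{C_2L\|T_0\|^2}1_{\|T_0\|\le1}\mid\sigma\bigr)\le3,\qquad
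\sum_{\|S_\sigma\|\le r}W_{h_0}(\sigma)e^{\frac12c_0L\|S_\sigma\|^2}\le2e^{CL^{4/5}}.
\end{equation*}
So the third contribution is at most $\exp(CL^{4/5})$ as well.
\end{proof}

\subsection{Continuation to arbitrary fugacity}
Enlarge $J$ so that it contains a point $h_1$ with $e^{h_1}<z_0$. By Proposition \ref{complex:prp} and compactness, $J$ has a bounded connected open neighborhood $\Omega$ on which $f_L:=\Xi_Le^{-LP}-g$ is holomorphic and satisfies $|f_L|\le\exp(CL^{4/5})$. On a small closed disc around $h_1$ we have $|f_L|\le Ce^{-\eta L/4}$ by \eqref{small}.

Let $U$ be a neighborhood of $J$ with compact closure in $\Omega$. By the two-constants theorem \cite[Section 4.3]{Ran}, or by Hadamard's three-circle theorem applied along chains of discs, there is an exponent $\vartheta\in(0,1)$, independent of $L$, such that
\begin{equation*}
\sup_U|f_L|\le\bigl(Ce^{-\eta L/4}\bigr)^{\vartheta}\bigl(e^{CL^{4/5}}\bigr)^{1-\vartheta}\le Ce^{-\vartheta\eta L/5}.
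\end{equation*}
Since $g$ is bounded away from zero on $U$, Theorem \ref{main:thm} follows.\qed

\subsection{Proofs of the corollaries}\label{cor:sec}

\begin{proof}[Proof of Corollary \ref{can:cor}]
We start from
\begin{equation*}
Z_{N,L}=\frac1{2\pi}\int_{-\pi}^\pi\Xi_L(h+\ii y)e^{-N(h+\ii y)}\,\dd y .
\end{equation*}
Let $y_0>0$ be small. Since $P''>0$, Theorem \ref{main:thm} and Laplace's method show that the range $|y|\le y_0$ yields the asserted expression. It remains to prove that $\sum_\sigma W_h(\sigma)e^{\ii y|\sigma|}$ is exponentially small, uniformly for $y_0\le|y|\le\pi$ and for real $h$ near a given $h_*$.

There is a constant $c_1>0$ such that $|1-p+pe^{\ii y}|\le1-2c_1$ whenever $p=p_h(x)$ with $0<x<1$. By the Schwarz lemma, every $f$ holomorphic on the disc $|\zeta|\le2/c_1$ satisfies
\begin{equation}\label{schwarz}
|(1-p)f(0)+pe^{\ii y}f(1)|\le(1-c_1)\sup|f| .
\end{equation}
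Let $t\in(0,r]$, let $\delta>0$ be small compared with $t$, and put $A:=X_L\cap(0,\delta)$. Then $\delta L/7\le|A|\le\delta L$. Group the configurations according to $\sigma^\circ:=\sigma\setminus A$.

If $\|\nu_{\sigma^\circ}-\nu_h\|>t$, all members of the group satisfy $\|\nu_\sigma-\nu_h\|>t/2$. By \eqref{conc}, these groups have exponentially small total weight.

For any other group we use Lemma \ref{F:lem} (i), and apply \eqref{schwarz} in each of the variables $\zeta_x$, $x\in A$, to $\exp\bigl(LF(h,\nu_{\sigma^\circ+\zeta}-\nu_h,1/L)\bigr)$. The exponent is real for real $\zeta$, and by \eqref{cauchy} it varies by at most $C+CL\delta(t+\delta)$ over the polydisc $|\zeta_x|\le2/c_1$. The sums over such a group thus satisfy
\begin{equation*}
\Bigl|\sum W_h(\sigma)e^{\ii y|\sigma|}\Bigr|\le Ce^{-L\delta(c_1/7-C(t+\delta))}\sum W_h(\sigma).
\end{equation*}
Choose $t$ and $\delta$ small, add up the groups, and use \eqref{conc} with $t=0$.
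\end{proof}

\begin{proof}[Proof of Corollary \ref{AL:cor}]
Put $f_\beta:=\varepsilon_h/\beta$ and $\chi_\beta:=k^2-\mu-f_\beta$. Eq.~\eqref{YY} takes the form
\begin{equation*}
\chi_\beta=\K(\mu+\chi_\beta-k^2)_++\beta^{-1}\K\log\bigl(1+e^{-\beta|f_\beta|}\bigr).
\end{equation*}
As in Section \ref{prelim:sec}, we have $0\le\chi_\beta\le M$ with $M$ independent of $\beta\ge1$. By \eqref{window}, the map $\chi\mapsto\K(\mu+\chi-k^2)_+$ is a contraction of $\{0\le\chi\le M\}$, with constant $\theta(\sqrt{\mu+M})/\pi$. Its fixed point $\chi$ defines $f=k^2-\mu-\chi$. The map preserves the class of even functions that are nonincreasing in $|k|$. Hence $f$ is even and strictly increasing in $|k|$, with $f(0)<0$, and it has exactly two zeros $\pm Q$.

The contraction property gives
\begin{equation*}
\beta\|f_\beta-f\|_\infty\le C\int_\R\log\bigl(1+e^{-\beta|f_\beta|}\bigr)\dd k .
\end{equation*}
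The integrand is dominated by $e^{-(k^2-\mu-M)_+}$. So $f_\beta\to f$ uniformly, and then the integral tends to $0$ by dominated convergence. It follows that $\ell_h-\beta(-f)_+\to0$, both in $L^1(\R)$ and at $k=0$, and that $n_h\to1_{[-Q,Q]}$ in $L^1(\R)$.

The first two terms of \eqref{g} therefore equal $-\beta E_a+o(1)$. By Hadamard's inequality for the terms of the Fredholm series, $D^\pm$ converges to the determinant $D^\pm_Q$ formed with $1_{[0,Q]}$ in place of $n_h$. It remains to check that $D^-_Q/D^+_Q=\mathcal{Z}(Q)$.

To this end regard $Q$ as a variable. Both sides equal $1$ at $Q=0$. Let $\mathcal{R}$ be the resolvent kernel of $\K$ on $[-Q,Q]$. The standard formula for the variation of a Fredholm determinant with an endpoint reads
\begin{equation*}
\partial_Q\log D_Q^\pm=-\mathcal{R}(Q,Q)\mp\mathcal{R}(Q,-Q).
\end{equation*}
Differentiating the equation for $\mathcal{Z}$ and integrating by parts gives $(\partial_k+\partial_Q)\mathcal{Z}(k)=2\mathcal{R}(k,-Q)\mathcal{Z}(Q)$. Both sides thus have the logarithmic derivative $2\mathcal{R}(Q,-Q)$.
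\end{proof}

\end{document}
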